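\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.45cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem (Theorem \ref{main})}
\newtheorem*{thmn}{Theorem (Theorems \ref{adm} and \ref{hom})}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\newcommand{\cind}{\textnormal{c-ind}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}
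\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bM}{\mathbf{M}}

\begin{document}

\title{Endomorphism Algebras of Mod-$p$ Representations of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\mathbb{Q}_p$, and let $\pi$ be a smooth mod-$p$ representation of $G$ of type $\mathrm{FP}_\infty$; for $\mathrm{U}(2,1)$, any finitely presented $\pi$ is allowed. We prove that $\End_G(\pi)$ satisfies a polynomial identity. For $\mathrm{GL}_n$ this is predicted by the categorical $p$-adic Langlands conjecture of Emerton, Gee and Hellmann. We also show that $\pi$ has a largest admissible subrepresentation, and that every simple supersingular Hecke module has finite multiplicity in the socle of $\pi^{I(1)}$. There is no restriction on the group, the base field or the prime.
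\end{abstract}

\maketitle

\section{Introduction}

This article concerns finiteness properties of smooth representations of a $p$-adic reductive group $G$ over an algebraically closed field $k$ of characteristic $p$. Over $\mathbb{C}$, Bernstein \cite{Be84} showed that the endomorphism algebra of a finitely generated representation is finite over a finitely generated commutative algebra. The corresponding finiteness theorem away from $p$ is due to Dat, Helm, Kurinczuk and Moss \cite{DHKM}. In both cases the commutative algebra comes from the center of the category, and its points reflect semisimple Langlands parameters.

In characteristic $p$, finiteness over the center is known for particular Hecke algebras. Kozio\l{} and Xu \cite{KX15} analyzed the algebra $\End_G(\cind_{I(1)}^G 1)$ for the unramified group $\mathrm{U}(2,1)$, where $I(1)$ is the pro-$p$-Iwahori subgroup. Its finite-dimensional simple modules have dimension at most two, and consist of one-parameter families together with finitely many supersingular characters. For general $G$, Vign\'eras \cite{Vi14} proved that this algebra is finite over its center, and Herzig \cite{He11} and Henniart--Vign\'eras \cite{HV15} treated the spherical Hecke algebras of weights.

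Bernstein's method does not extend to other representations. The center of the category is essentially trivial (\cite{Do22}; see \cite{SS26} for the graded center of the compact derived category). Irreducible representations may be nonadmissible \cite{Le19}, and may have no central character \cite{Le25}. Universal supersingular representations can be nonadmissible as well \cite{FLLMR}.

Nevertheless, Emerton, Gee and Hellmann \cite[Section 6.1]{EGH} conjecture that finitely presented representations of $\mathrm{GL}_n(F)$ embed fully faithfully into bounded complexes of coherent sheaves on a stack of Langlands parameters. The endomorphism algebra of such a complex acts on the cohomology sheaves with nilpotent kernel, so it satisfies a polynomial identity. The conjecture thus predicts a strong form of commutativity, which is invisible in the center. Our goal is to prove this prediction for representations of finite type, for every reductive group.

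We say that $\pi$ is \emph{of finite type} if all the functors $\Ext^i_G(\pi,-)$ commute with filtered colimits. This holds if $\pi$ is of type $\mathrm{FP}_\infty$, that is, if it has a resolution by finite sums of compact inductions of finite-dimensional representations of compact open subgroups. In particular it holds if $\pi$ is a compact object of the derived category. For groups such as $\mathrm{U}(2,1)$, $\mathrm{SL}_2$ and $\mathrm{PGL}_2$, it holds for every finitely presented $\pi$ (Lemma \ref{tree}; compare Shotton \cite{Sh20}).

\begin{thmi}
Let $\pi$ be of finite type. There are a nilpotent ideal $\mathfrak{n}$ of $\End_G(\pi)$ and an embedding of algebras
$$\End_G(\pi)/\mathfrak{n}\hookrightarrow \prod_{j=1}^m\End_{k[\Lambda_j]}(C_j),$$
where $\Lambda_j$ is a lattice of rank at most the split rank of $G$, and $C_j$ is a finitely generated $k[\Lambda_j]$-module. In particular, $\End_G(\pi)$ satisfies a polynomial identity.
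\end{thmi}

The lattices $\Lambda_j$ lie in the centers of Levi subgroups, and the $C_j$ are ``cuspidal parts'' of the socles of the ordinary parts of $\pi$. The picture of \cite{KX15}, with families coming from Levi subgroups and a finite remainder, therefore persists for all representations of finite type. It follows that $\pi$ is a finite sum of indecomposable representations, and that Schur's lemma holds when $\pi$ is irreducible. The same analysis bounds the admissible and the supersingular parts of $\pi$.

\begin{thmn}
Let $\pi$ be of finite type.
\begin{enumerate}[(i)]
\item The sum of all admissible subrepresentations of $\pi$ is admissible.
\item If $\tau$ is finitely generated, and its Jacquet modules for all proper parabolic subgroups vanish, then $\Hom_G(\tau,\pi)$ is finitely generated over the group algebra of the center of $G$.
\end{enumerate}
\end{thmn}

We now describe the method. A vector of $\pi$ is represented by a cocycle with values in $\Cc(G)$, and we try to shrink the support of this cocycle. Under the Cartan projection the support lies in a polytope, whose facets we push inwards one at a time. A slab next to a distant facet is parabolically induced, so it can be studied on a Levi subgroup. The difficulty in higher rank is that truncating a complex creates cohomology in negative degrees. We overcome this by proving, by induction on the rank, that cocycles can be filled while respecting any finite set of linear bounds on their support, up to a sublinear error (Theorem \ref{control}).

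The description of functions near infinity in Proposition \ref{slab} is a version of Bernstein's asymptotics, as developed in \cite{BK15} and \cite{SV17}. Shrinking supports direction by direction is an idea of Bieri--Strebel \cite{BS80} and Bieri--Renz \cite{BR88}. The functor of Section \ref{const} is a form of Emerton's ordinary parts \cite{Em10}, and Lemma \ref{step} elaborates on the triangularity of the Satake transform (\cite{He11}, \cite{HV15}). We use Heyer's derived Jacquet functor \cite{Hey23}. The limits of our results are discussed in Section \ref{remarks}.

\section{Notation}

\subsection{General Notation}
Let $F$ be a finite extension of $\mathbb{Q}_p$ with uniformizer $\varpi$, and let $G$ be the group of $F$-points of a connected reductive $F$-group. All representations are smooth and defined over $k$, and $D(G)$ denotes their derived category. We let $G\times G$ act on $\Cc(G)$ by $((g_1,g_2)f)(x)=f(g_1^{-1}xg_2)$.

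Fix a maximal split torus $S$ with centralizer $T$, and a minimal parabolic subgroup containing $T$, with set of simple roots $\Delta$. Let $K$ be the parahoric subgroup of a special vertex in the apartment of $S$, and let $\widetilde{K}$ be the stabilizer of that vertex in the extended building. A \emph{weight} is an irreducible representation of $K$; there are finitely many. Let $\Lambda_G$ be the lattice of elements $\xi(\varpi)$, where $\xi$ runs over the cocharacters of the maximal split central torus.

For $\alpha\in\Delta$, we let $P=MN$ be the maximal standard parabolic subgroup whose Levi subgroup $M$ has simple roots $\Delta\smallsetminus\{\alpha\}$, and we let $\ol P=M\ol N$ be its opposite. We suppress $\alpha$ from this notation. Put $K_M=K\cap M$, $N_0=K\cap N$ and $\ol N_0=K\cap\ol N$. If $\sigma$ is a weight, then $\sigma_M:=\sigma^{\ol N_0}$ is a weight of $M$, and it maps isomorphically onto $\sigma_{N_0}$ (see \cite{HV15}). We write $\pr:\sigma\to\sigma_M$ for the resulting projection.

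\subsection{Cartan Projections}
Let $\fa=X_*(S)\otimes\mathbb{R}$, and let $\nu:T\to\fa$ be the homomorphism satisfying $\chi(\nu(s))=-\mathrm{val}(\chi(s))$ for $s\in S$ and $\chi\in X^*(S)$. Write $t\le t'$ if $t'-t$ is a nonnegative combination of simple coroots. A linear form on $\fa$ is \emph{dominant} if it is nonnegative on the simple coroots. Let $\omega_\alpha$ be the fundamental weights, taken in the span of the roots, and fix $\rho\in\fa$ with $\alpha(\rho)=1$ for all $\alpha\in\Delta$.

The Cartan projection $\kappa:G\to\fa$ is the $K$-biinvariant map equal to $\nu$ on the elements $z\in T$ with $\nu(z)$ dominant. We write $\kappa_M$ for the Cartan projection of $M$. We use the decomposition $G=PK$ and the following standard facts (\cite[4.4.4]{BT72}; see also \cite{HV15}).
\begin{enumerate}[(C1)]
\item We have $\kappa(gg')\le\kappa(g)+\kappa(g')$.
\item If $m\in M$, and $u\in N$ or $u\in\ol N$, then $\kappa_M(m)$ lies in the convex hull of the Weyl orbit of $\kappa(um)$. In particular $\kappa_M(m)\le\kappa(um)$.
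\item If $z\in T$ and $\nu(z)$ is dominant, then $KzK\cap Nz\widetilde K\subset z\widetilde K$.
\end{enumerate}
By (C1), translation by a compact set changes $\kappa$ by a bounded amount. If $m\in M$ and $\alpha(\kappa_M(m))\ge0$, then $\kappa(m)=\kappa_M(m)$. As $\alpha(\kappa_M(m))\to\infty$, conjugation by $m$ contracts compact subsets of $\ol N$ uniformly to $1$, and conjugation by $m^{-1}$ does the same for $N$.

The \emph{radius} of $g\in G$ is $\max_{\alpha}\omega_\alpha(\kappa(g))/\omega_\alpha(\rho)$, or $0$ if $\Delta$ is empty. A set of bounded radius is relatively compact modulo $\Lambda_G$.

\section{Complexes of Finite Type}

\subsection{Standard Representations}
A representation is \emph{standard} if it is a finite sum of representations $\cind_H^G V$, with $H$ compact open and $V$ finite-dimensional. It is \emph{finitely presented} if it is the cokernel of a map between standard representations. For $Y\in D(G)$ and a representation $A$, we set
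$$E^i_Y(A):=\Hom_{D(G)}(Y,A[i]).$$

\begin{defn}
A bounded complex $Y$ is \emph{of finite type} if every $E^i_Y$ commutes with filtered colimits.
\end{defn}

Since $\Ext^i_G(\cind_H^GV,A)=H^i(H,V^\vee\otimes A)$, bounded complexes of standard representations and representations of type $\mathrm{FP}_\infty$ are of finite type. A representation of finite type is finitely generated.

\begin{lemma}\label{strict}
If $Y$ is of finite type, then $Y\oplus Y[1]$ is isomorphic in $D(G)$ to a bounded complex of standard representations.
\end{lemma}

\begin{proof}
The extended building is contractible. It has a $G$-invariant cell structure with finitely many orbits of cells and compact open stabilizers. Tensoring its chain complex with $Y$ gives a bounded complex, quasi-isomorphic to $Y$, whose terms are finite sums of compact inductions from these stabilizers. This complex is the filtered union of its subcomplexes of standard representations. As $Y$ is of finite type, it is a direct summand in $D(G)$ of one of them, say $Y'$.

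The cone of the complementary projector on $Y'$ is $Y\oplus Y[1]$, which is therefore an iterated extension of shifts of standard representations. It remains to check that, if $Y''$ is a bounded complex of standard representations, then the cone of any morphism $\cind_H^GV[i]\to Y''$ in $D(G)$ is isomorphic to another such complex. Represent the morphism by a quasi-isomorphism $V'\to V[i]$ and a chain map $V'\to Y''$ of bounded complexes of $H$-representations. These representations are locally finite, so $V'$ contains a finite-dimensional quasi-isomorphic subcomplex $V''$, constructed from the top degree downwards. Now take the mapping cone of $\cind_H^GV''\to Y''$.
\end{proof}

\begin{lemma}\label{tree}
If $G$ has semisimple rank one and compact center, then every finitely presented representation $\pi$ is of finite type.
\end{lemma}

\begin{proof}
The building is a tree. The first step of the previous proof writes $\pi$ as a filtered colimit of cokernels of injective maps between standard representations. These cokernels are of finite type, and $\pi$ is a direct summand of one of them.
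\end{proof}

\subsection{Positive Complexes}
Call a representation \emph{locally injective} if it is injective over every compact open subgroup. It is then injective over every compact subgroup. Recall that a representation $A$ of a profinite group $H$ is injective if and only if $A^{H'}$ is injective over $k[H/H']$ for every open normal subgroup $H'$. We use the following principle repeatedly.
\begin{enumerate}
\item[(I)] Let $A^\bullet$ be a bounded below complex of locally injective representations with no cohomology in negative degrees. If $V$ is a representation of a compact subgroup $H$, then $\Hom_H(V,A^\bullet)$ has no cohomology in negative degrees, and its $H^0$ is $\Hom_H(V,H^0(A^\bullet))$.
\end{enumerate}

Fix an injective resolution $k\to J^\bullet$ of the trivial representation of $G$. We let $G\times G$ act on $\Cc(G)\otimes J^j$, acting on $J^j$ through the right factor. This representation is locally injective. Indeed, over a compact open subgroup $H_2$, the representation $J^j$ is a summand of a sum of copies of $C^\infty(H_2)$, and $H_1\times H_2$ acts freely on $G\times H_2$ for any compact open $H_1$.

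When $E^i_Y$ or $\Hom_G(Y,-)$ is applied to a representation of a product of two groups, it is applied to the right factor, and the left factor acts on the result. If $Y$ is a bounded complex of standard representations, then $E^i_Y(\Cc(G))$ is the cohomology of
$$Q:=\Hom^\bullet_G(Y,\Cc(G)\otimes J^\bullet).$$
This is a bounded below complex of locally injective representations of $G$.

\begin{defn}
A complex $Y$ of finite type is \emph{positive} if $E^i_Y(\Cc(G))=0$ for $i<0$. We then put $\pi_Y:=E^0_Y(\Cc(G))$.
\end{defn}

Replacing $Y$ by $Y\oplus Y[1]$ affects neither positivity nor $\pi_Y$. By Lemma \ref{strict}, we may therefore assume that a positive complex is a bounded complex of standard representations.

\begin{prop}\label{dual}
Every representation $\pi$ of finite type is of the form $\pi_Y$ with $Y$ positive.
\end{prop}

\begin{proof}
The functor $\Hom_G(-,\Cc(G))$ sends $\cind_H^GV$ to $\cind_H^GV^\vee$. It is an anti-equivalence of the category of standard representations, because morphisms on both sides are given by the same compactly supported biequivariant functions on $G$. By Lemma \ref{strict}, $\pi\oplus\pi[-1]$ is thus represented by $\Hom^\bullet_G(Y,\Cc(G))$, for a bounded complex $Y$ of standard representations. This complex computes $E^i_Y(\Cc(G))$, since $\Cc(G)$ is locally injective for the right factor.
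\end{proof}

\section{Constant Terms}\label{const}

\subsection{Ordinary Parts}
Fix $\alpha\in\Delta$. For a representation $\pi$ of $G$, we define
$$R(\pi):=\varinjlim_{N'}\pi^{N'}.$$
Here $N'$ runs over the compact open subgroups of $\ol N$, and the transition maps are the traces $\tr_{N''/N'}=\sum_{u\in N''/N'}u$. This is a left exact functor to representations of $M$. On admissible representations it agrees with the functor of ordinary parts, and so preserves admissibility \cite{Em10}. Restriction to $\sigma_M=\sigma^{\ol N_0}$ gives the \emph{constant term map}
$$s_\alpha:\Hom_K(\sigma,\pi)\to\Hom_{K_M}(\sigma_M,R(\pi)).$$

For $f\in\Cc(G)$ which is left invariant under $N'$, put $(\Sigma_{N'}f)(g)=\sum_{u\in N'\backslash\ol N}f(ug)$. These maps are compatible with traces. They give an $M\times G$-equivariant isomorphism
\begin{equation}\label{sigma}
R(\Cc(G))\cong\Cc(\ol N\backslash G)=\Ind_{\ol P}^G\Cc(M),
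\end{equation}
where $R$ is taken for the left factor and the induction for the right factor.

By Heyer \cite[Theorems A and B]{Hey23}, the functor $\Ind_{\ol P}^G:D(M)\to D(G)$ has a left adjoint, which preserves bounded complexes. We denote it by $Y\mapsto Y_M$.

\begin{prop}\label{levi}
If $Y$ is positive, then so is $Y_M$, and $\pi_{Y_M}\cong R(\pi_Y)$.
\end{prop}

\begin{proof}
Parabolic induction commutes with filtered colimits, so $Y_M$ is of finite type. By \eqref{sigma} and adjunction, $E^i_{Y_M}(\Cc(M))=H^i(R(Q))$. Now apply (I) to the groups $N'$.
\end{proof}

\subsection{Induced Representations}
Let $W$ be a representation of $M$. For $w\in W$, let $e_{N'}(w)\in\Ind_P^GW$ be the function with support in $PN'$ which is equal to $w$ on $N'$. Note that $\tr_{N''/N'}e_{N'}(w)=e_{N''}(w)$.

\begin{lemma}\label{trace}
Let $f\in(\Ind_P^GW)^{\ol N_0}$. For all sufficiently large $N'$, we have
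$$\tr_{N'/\ol N_0}f=e_{N'}\Big(\sum_{u\in N'/\ol N_0}f(u)\Big).$$
\end{lemma}

\begin{proof}
Let $g\notin P\ol N$. We claim that $A_g:=\ol N\cap g^{-1}Ng$ contains a copy of $\mathbb{Q}_p$. We may assume that $g$ represents a nontrivial Weyl group element which is minimal in its double coset for the Weyl group of $M$. Then $A_g$ contains the root group of $-\alpha$, which proves the claim.

Suppose $N'$ contains the compact set $\{u\in\ol N:u^p\in\ol N_0\}$. By the claim, $A_g\cap N'\not\subset\ol N_0$ for every $g\notin P\ol N$. Applying this to the elements $gu$, we see that the pro-$p$ group $A_g\cap N'$ has no fixed point on $N'/\ol N_0$. The function $u\mapsto f(gu)$ is constant on its orbits, so $\tr_{N'/\ol N_0}f$ vanishes at $g$. Hence this trace has compact support in $P\backslash P\ol N\cong\ol N$. After enlarging $N'$, the trace is $N'$-invariant and supported in $PN'$, as required.
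\end{proof}

For $u\in\ol N$, choose $m(u)\in M$ and $k(u)\in K$ with $u\in Nm(u)k(u)$.

\begin{lemma}\label{HC}
If $u\in\ol N\smallsetminus\ol N_0$, then $\kappa_M(m(u))\le0$ and $\omega_\alpha(\kappa_M(m(u)))<0$.
\end{lemma}

\begin{proof}
Choose $z\in\Lambda_M$ with $\nu(z)$ dominant and $zuz^{-1}\in K$. Then $zu\in Kz\cap Nzm(u)K$, and (C2) gives $\kappa_M(m(u))\le0$. Suppose that $\omega_\alpha(\kappa_M(m(u)))=0$. Then $\kappa_M(m(u))$ is $M$-dominant, and is a nonpositive combination of the simple coroots of $M$, so it is $0$. Thus $m(u)\in\widetilde K$, and (C3) gives $u\in\widetilde K\cap\ol N=\ol N_0$.
\end{proof}

By Frobenius reciprocity, an element $w\in\Hom_{K_M}(\sigma_M,W)$ corresponds to the element $x_w\in\Hom_K(\sigma,\Ind_P^GW)$ given by $x_w(v)(g)=w(\pr(gv))$ for $g\in K$. For $N'\supset\ol N_0$ normalized by $K_M$, we define an operator $\gamma$ on $\Hom_{K_M}(\sigma_M,W)$ by
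\begin{equation}\label{gamma}
(\gamma w)(v):=\sum_{u\in N'/\ol N_0}x_w(v)(u)=w(v)+\sum_{u\ne1}m(u)\,w(\pr(k(u)v)).
\end{equation}
This operator is natural in $W$.

\section{Sequences of Functions}

\subsection{Gauges}
We consider two spaces $\Omega$, each with a transitive action of a group $\mathcal{G}$. The first is $G$, with $\mathcal{G}=G\times G$. The second is $\ol N\backslash G$, with $\mathcal{G}=M\times G$. On the second we set $\kappa(\ol Nmg):=\kappa_M(m)$ for $m\in M$ and $g\in K$, and we take the notions of radius and dominance from $M$. In both cases the left factor acts freely, and compact subsets of $\mathcal{G}$ change $\kappa$ by a bounded amount.

\begin{defn}
A \emph{gauge} $b$ consists of a sequence of positive reals $r_n\to\infty$, a finite family $\cL$ of rational dominant forms on $\fa$, and real numbers $c_{\lambda,n}$ for $\lambda\in\cL$. A sequence of subsets $\Omega_n\subset\Omega$ is \emph{bounded by $b$} if, uniformly for $x\in\Omega_n$, the radius of $x$ is $O(r_n)$ and
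$$\lambda(\kappa(x))\le c_{\lambda,n}+o(r_n)\qquad\text{for all }\lambda\in\cL.$$
We also allow the gauge $\infty$, which bounds every sequence.
\end{defn}

Consider the sequences in $\Cc(\Omega)$ whose supports are bounded by $b$, modulo those which are eventually zero. The group $\mathcal{G}$ acts on this space. We denote the subspace of smooth vectors by $\cF(b)$ if $\Omega=G$, and by $\ol\cF(b)$ if $\Omega=\ol N\backslash G$. Replacing $\Cc(\Omega)$ by $\Cc(\Omega)\otimes J^\bullet$ gives complexes $\fF(b)$ and $\ol\fF(b)$. A gauge for $G$ is also a gauge for $M$. Writing $\cF_M(b)$ for the first construction applied to $M$, we have
$$\ol\cF(b)=\Ind_{\ol P}^G\cF_M(b).$$
By (C2), $\Sigma_{N'}$ maps $\fF(b)^{N'}$ to $\ol\fF(b)$.

\begin{lemma}\label{resol}
The complexes $\fF(b)$ and $\ol\fF(b)$ are locally injective resolutions of $\cF(b)$ and $\ol\cF(b)$.
\end{lemma}

\begin{proof}
The argument is the same in both cases. Let $H'$ be an open normal subgroup of a compact open subgroup $H$ of $\mathcal{G}$. Then $\fF(b)^{H'}$ is the filtered union of the complexes
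$$\prod_n(\Cc(\Omega_n)\otimes J^\bullet)^{H'}\Big/\bigoplus_n(\Cc(\Omega_n)\otimes J^\bullet)^{H'},$$
where $(\Omega_n)$ runs over the sequences of $H$-stable sets bounded by $b$. As in Section 3.2, the terms of $\Cc(\Omega_n)\otimes J^\bullet$ are injective over $H$. Products and filtered colimits of injective $k[H/H']$-modules are injective, so $\fF(b)$ is locally injective. Its cohomology is a filtered colimit of quotients $\prod_n/\bigoplus_n$ of the groups $H^j(H',\Cc(\Omega_n))$. It therefore suffices to find arbitrarily small $H$, and open subgroups $H'\subset H$, for which the restriction map
$$H^j(H,\Cc(\Omega))\to H^j(H',\Cc(\Omega))$$
is zero for all $j>0$.

Embed $\mathcal{G}$ in a general linear group. Take $H=\exp(\mathfrak{h})$ and $H'=\exp(p\mathfrak{h})$, where $\mathfrak{h}$ is a small $\mathbb{Z}_p$-lattice in $\mathrm{Lie}\,\mathcal{G}$ with $[\mathfrak{h},\mathfrak{h}]\subset p^2\mathfrak{h}$. The stabilizer $\mathcal{G}_x$ of a point is an algebraic subgroup. Hence $H_x=\exp(\mathfrak{h}\cap\mathrm{Lie}\,\mathcal{G}_x)$ is a uniform group, with Frattini subgroup $H'_x$. By Lazard's theorem (\cite{La65}, \cite{SW00}), the ring $H^*(H_x,k)$ is generated in degree one, so its restriction to $H'_x$ vanishes in positive degrees. We conclude by Shapiro's lemma.
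\end{proof}

\subsection{Slabs}
\begin{defn}
Let $\mu_n\in\fa$ be a sequence of norm $O(r_n)$. Let $b$ be a gauge whose family includes all the $\omega_\beta$, $\beta\in\Delta$, with bounds $\omega_\beta(\mu_n)$. Let $b'$ be obtained from $b$ by replacing $\mu_n$ with $\mu'_n=\mu_n-\frac14r_n\alpha^\vee$. We call $(b,b')$ an \emph{$\alpha$-step} if $\alpha(\mu'_n)\ge r_n/2$ for all $n$. We then put
$$\cS:=\cF(b)/\cF(b'),\qquad\ol\cS:=\ol\cF(b)/\ol\cF(b').$$
\end{defn}

By Lemma \ref{resol}, $\fF(b)/\fF(b')$ is a locally injective resolution of $\cS$, and its $N'$-invariants are $\fF(b)^{N'}/\fF(b')^{N'}$. Thus $\Sigma_{N'}$ induces a map $(\fF(b)/\fF(b'))^{N'}\to\ol\fF(b)/\ol\fF(b')$, and in particular a map $\cS^{N'}\to\ol\cS$.

\begin{prop}\label{slab}
For an $\alpha$-step there is a $G\times G$-equivariant isomorphism $\cS\cong\Ind_P^G\ol\cS$, where we induce in the left factor. Under this isomorphism, $\Sigma_{N'}\circ e_{N'}$ is the identity of $\ol\cS$.
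\end{prop}

\begin{proof}
For a given index $n$, call an element of $G$ (resp.\ $M$) \emph{deep} if the value of $\alpha\circ\kappa$ (resp.\ $\alpha\circ\kappa_M$) on it exceeds $r_n/4$, and \emph{shallow} otherwise. We have
$$2\omega_\alpha=\alpha+\sum_{\beta\ne\alpha}|\langle\alpha,\beta^\vee\rangle|\,\omega_\beta.$$
Hence a sequence of sets of shallow elements which is bounded by $b$ is also bounded by $b'$. In other words, shallow elements may be ignored in $\cS$ and in $\cF_M(b)/\cF_M(b')$.

Let $M^+=\{m\in M:\alpha(\kappa_M(m))\ge0\}$. Restriction of functions to $M^+$, followed by extension by zero to $M$, gives a map
$$\res:\cS\to\cF_M(b)/\cF_M(b').$$
It is $M\times M$-equivariant, because a fixed translate of a deep element lies in $M^+$ when $n$ is large. Let $(f_n)\in\cF(b)$, $u\in N$ and $\ol u\in\ol N$. The $f_n$ are eventually biinvariant under a fixed open subgroup. By the contraction property of Section 2.2, $f_n(um\ol u)=f_n(m)$ for large $n$ and all deep $m\in M$. So $\res$ is $P\times\ol P$-equivariant, and it induces a map
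$$\cS\to\Ind_{P\times\ol P}^{G\times G}\big(\cF_M(b)/\cF_M(b')\big)=\Ind_P^G\ol\cS.$$
This map is injective, since $G=KM^+K$ and every vector has a finite orbit under $K\times K$.

To prove surjectivity, let $(\phi_n)\in\cF_M(b)$ be supported on deep elements. Let $H=H^-H^0H^+$ be a small open normal subgroup of $K$, with an Iwahori decomposition relative to $\ol N$, $M$ and $N$, such that the $\phi_n$ are $H^0$-biinvariant. For large $n$ and deep $m$, contraction gives
\begin{equation}\label{iwahori}
HmH=H^-(H^0mH^0)H^+.
\end{equation}
Define $f_n$ to be $\phi_n(m)$ on $HmH$ for deep $m\in M$, and zero elsewhere. By \eqref{iwahori} and uniqueness of the decomposition in $\ol NMN$, this is well defined, and $\res(f)=\phi$.

Suppose that $g_1^{-1}m'g_2\in HmH$, with $g_1,g_2\in K$, $m'\in M^+$ and $m$ deep. Then $m'$ is deep as well. Choose a compact subset $O$ of $\ol NP/P$ having measure greater than $1/2$ for the $K$-invariant probability measure on $G/P$. Any two $K$-translates of $O$ meet. For large $n$, both $m$ and $m'$ map $O$ into $HP/P$. It follows that $g_1^{-1}HP$ meets $HP$, so $g_1\in PH$. The same argument, applied to the inverses and to $G/\ol P$, gives $g_2\in\ol PH$. The image of $f$ is therefore the $H\times H$-invariant function with support in $PH\times\ol PH$ and value $\phi$ at $1$. Such functions generate the induced representation, which proves surjectivity.

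Finally, let $w\in\ol\cS$ be the $H$-invariant function with support in $\ol PH$ and value $\phi$ at $1$. We have just seen that $f=e_{H^-}(w)$, and \eqref{iwahori} shows that $\Sigma_{H^-}f=w$. Taking $H^-\subset N'$ and applying the trace gives $\Sigma_{N'}e_{N'}(w)=w$. These vectors $w$ generate $\ol\cS$ under the right factor, which proves the last claim.
\end{proof}

\section{Control of Supports}

The following is the technical core of the article.

\begin{thm}\label{control}
Let $Y$ be positive, and let $b$ be a gauge. Then $E^i_Y(\cF(b))=0$ for $i<0$, and the map $E^0_Y(\cF(b))\to E^0_Y(\cF(\infty))$ is injective.
\end{thm}

We argue by induction on $|\Delta|$. Throughout this section we assume the theorem for the proper Levi subgroups of $G$. We take $Y$ to be a bounded complex of standard representations, and we write $E^i=E^i_Y$.

\subsection{Cochains of Bounded Radius}
For a finite-dimensional representation $V$ of $K$, put $\cC_V:=\Hom_K(V,Q)$. By (I), this complex has no cohomology in negative degrees, and $H^0(\cC_V)=\Hom_K(V,\pi_Y)$.

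A cochain of $\cC_V$ is a finite collection of $K\times H_l$-equivariant maps $V\otimes V_l\to\Cc(G)\otimes J^j$, where the $\cind_{H_l}^GV_l$ are the summands of the terms of $Y$. It therefore has a support in $G$. The differential of $J^\bullet$ does not enlarge supports, and that of $Y$ multiplies them by a fixed compact set.

Given a finite family $\cL$ of rational dominant forms and $c\in\mathbb{R}^{\cL}$, we write $x\preceq(c,R)$ if the support of $x$ has radius at most $R$ and satisfies $\lambda\circ\kappa\le c_\lambda$ for all $\lambda\in\cL$. A real number is added to $c$ coordinatewise. We also put
$$\cC_V(b):=\Hom_K(V,\Hom^\bullet_G(Y,\fF(b))).$$
This is the complex of sequences of cochains bounded by $b$, modulo those which are eventually zero.

\begin{lemma}\label{bounded}
Fix $V$, $\cL$, a degree $i$ and a radius $R_0$.
\begin{enumerate}[(i)]
\item The classes in $H^i(\cC_V)$ of the cocycles of radius at most $R_0$ form a finitely generated $k[\Lambda_G]$-module.
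\item There is a constant $B$ such that, for any $c$, every coboundary $x\preceq(c,R_0)$ of degree $i$ is of the form $dy$ with $y\preceq(c+B,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, we may assume that each $\lambda\circ\kappa$ takes integer values, and that $c\in\mathbb{Z}^{\cL}$. Choose an integer $B_0$ bounding the increase of the radius and of each $\lambda\circ\kappa$ under the differential. Let $a_0$ be the top degree of $Y$. Define $\mathcal{B}_c\subset\cC_V$ by requiring that the components coming from $Y^a$ be $\preceq(c+(a_0-a)B_0,\,R_0+(a_0-a)B_0)$. This is a subcomplex, and it contains every $x\preceq(c,R_0)$.

The sum $\mathcal{B}=\bigoplus_c\mathcal{B}_c$ is a complex of graded modules over the noetherian ring $k[\Lambda_G][t_\lambda:\lambda\in\cL]$. Here $\Lambda_G$ acts by translation, and $t_\lambda$ acts by the inclusion which raises $c_\lambda$ by one. Filter $\mathcal{B}$ by the degree in $Y$. Each graded piece is a direct sum over double cosets $KgH_l$ of bounded radius, and these are finite in number modulo $\Lambda_G$. The $H^i$ of each summand is the tensor product of $k[t_\lambda:\lambda\in\cL]$ with a cohomology group of $H_l\cap g^{-1}Kg$ with finite-dimensional coefficients. That group is finite-dimensional \cite{La65}. Hence $H^i(\mathcal{B})$ is finitely generated, and the case $\cL=\emptyset$ gives (i).

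The kernel of $H^i(\mathcal{B})\to\bigoplus_cH^i(\cC_V)$ is then generated by finitely many homogeneous cocycles $dy_j\in\mathcal{B}_{c_j}$, with $y_j\in\cC_V$. Modulo $d\mathcal{B}_c$, a coboundary $x\in\mathcal{B}_c$ is thus a linear combination of cochains $d(zy_j)$, where $z\in\Lambda_G$ satisfies $c_{j,\lambda}+\lambda(\nu(z))\le c_\lambda$ for all $\lambda$. This gives (ii).
\end{proof}

\subsection{Shrinking Supports}
\begin{defn}
A cocycle of $\cC_V$ is \emph{negligible} in either of the following cases:
\begin{enumerate}[(a)]
\item its degree is negative;
\item its degree is zero, $V$ is a weight, and its class is killed by $s_\alpha$ for every $\alpha\in\Delta$.
\end{enumerate}
\end{defn}

This property depends only on the cohomology class.

\begin{lemma}\label{step}
Let $(b,b')$ be an $\alpha$-step, and put $W=E^0(\ol\cS)$.
\begin{enumerate}[(i)]
\item We have $E^i(\cS)=0$ for $i<0$, and $E^0(\cS)\cong\Ind_P^GW$.
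\item A sequence $x\in\cC_V(b)$ of negligible cocycles of a fixed degree is cohomologous in $\cC_V(b)$ to an element of $\cC_V(b')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{levi}, we may apply Theorem \ref{control} to $Y_M$. By adjunction, $E^i(\ol\cF(b'))$ and $E^i(\ol\cF(b))$ vanish for $i<0$, and both of the maps
\begin{equation}\label{inj}
E^0(\ol\cF(b'))\to E^0(\ol\cF(b))\to E^0(\ol\cF(\infty))
\end{equation}
are injective. Therefore $E^i(\ol\cS)=0$ for $i<0$. As a representation of the right factor, $\Ind_P^G\ol\cS$ is isomorphic to $C^\infty(P\backslash G)\otimes\ol\cS$. Proposition \ref{slab} thus gives $E^i(\cS)=\Ind_P^GE^i(\ol\cS)$, which proves (i).

For (ii), put
$$\fS=\Hom^\bullet_G(Y,\fF(b)/\fF(b')),\qquad\ol\fS=\Hom^\bullet_G(Y,\ol\fF(b)/\ol\fF(b')).$$
Principle (I) applies to both complexes, and $\cC_V(b)/\cC_V(b')=\Hom_K(V,\fS)$. This settles the case of negative degree. Now let $x$ have degree zero, and let $V=\sigma$ be a weight. The class of $x$ in the quotient is an element $x_w$ of $\Hom_K(\sigma,\Ind_P^GW)$, and we must show that $w=0$. Choose $N'$ normalized by $K_M$, and so large that Lemma \ref{trace} applies to $x_w(v)$ for all $v\in\sigma_M$. Define $\gamma$ by \eqref{gamma}.

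We first show that $\gamma w=0$. Let $v\in\sigma_M$. By (I) we have $H^0(\fS^{N'})=(\Ind_P^GW)^{N'}$, and the class of $\tr_{N'/\ol N_0}x(v)$ in this space is $e_{N'}((\gamma w)(v))$. Apply $E^0$ to the composite
$$\ol\cS\xrightarrow{e_{N'}}(\fF(b)/\fF(b'))^{N'}\xrightarrow{\Sigma_{N'}}\ol\fF(b)/\ol\fF(b'),$$
which is the augmentation by Proposition \ref{slab}. We find that the cocycle
$$\Sigma_{\ol N_0}x(v)=\Sigma_{N'}\tr_{N'/\ol N_0}x(v)$$
has class $(\gamma w)(v)$ in $H^0(\ol\fS)=W$. On the other hand, $v\mapsto\Sigma_{\ol N_0}x_n(v)$ represents $s_\alpha([x_n])=0$ in $H^0(\Hom_{K_M}(\sigma_M,R(Q)))$. It is therefore the coboundary of a $K_M$-equivariant cochain, and these cochains form a smooth sequence. So the class of $\Sigma_{\ol N_0}x(v)$ vanishes in $E^0(\ol\cF(\infty))$. By \eqref{inj} it vanishes in $E^0(\ol\cF(b))$, and hence in $W$.

It remains to show that $\gamma$ is injective. Formula \eqref{gamma} defines an endomorphism $\gamma=1+\gamma'$ of the complex $\Hom_{K_M}(\sigma_M,R(Q))$. By (C1) and Lemma \ref{HC}, the operator $\gamma'$ does not increase the maximum of any $G$-dominant form on the support of a cochain. It lowers the maximum of $\omega_\alpha$ by at least a fixed positive amount, and it increases the radius by a bounded amount. We can therefore choose integers $l_n=O(r_n)$ such that the sequence of operators $(\gamma')^{l_n}$ sends sequences bounded by $b$ to sequences bounded by $b'$. The sequence $\sum_{0\le j<l_n}(-\gamma')^j$ preserves both bounds, and so it inverts $\gamma$ on $\Hom_{K_M}(\sigma_M,\ol\fS)$. Passing to $H^0$, we conclude that $\gamma$ is bijective on $\Hom_{K_M}(\sigma_M,W)$.
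\end{proof}

We now push in all the facets in turn. Enumerate $\Delta=\{\alpha_1,\dots,\alpha_d\}$. Given a gauge with scale $(r_n)$, let $b_j$ (for $0\le j\le d$) be the gauge obtained by adjoining the forms $\omega_\beta$ with the bounds $\omega_\beta(\mu_{j,n})$, where
\begin{equation}\label{chain}
\mu_{j,n}=r_n\rho-\tfrac14r_n(\alpha_1^\vee+\dots+\alpha_j^\vee).
\end{equation}
Since $\alpha_j(\mu_{j,n})\ge r_n/2$, the pair $(b_{j-1},b_j)$ is an $\alpha_j$-step. Fix $\theta\in(0,1)$ such that $\theta\omega_\beta(\rho)>\omega_\beta(\rho)-\frac14$ for all $\beta\in\Delta$. A sequence bounded by $b_d$ then has radius at most $\theta r_n$ for large $n$.

\begin{lemma}\label{shrink}
Fix $V$, $\cL$, a degree $i$ and $\varepsilon>0$. There exists $R_0$ such that, for every negligible cocycle $x\preceq(c,R)$ of degree $i$, we can find a cochain $y$ with
$$y\preceq(c+\varepsilon R,\,2R)\qquad\text{and}\qquad x-dy\preceq(c+\varepsilon R,\,R_0).$$
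\end{lemma}

\begin{proof}
Put $\varepsilon'=(1-\theta)\varepsilon$. We claim that, if $R$ exceeds some $R_0$, there is $y\preceq(c+\varepsilon'R,2R)$ with $x-dy\preceq(c+\varepsilon'R,\theta R)$. The lemma follows by iterating the claim and summing the geometric series of errors.

If the claim fails, there are counterexamples $x_n\preceq(c_n,r_n)$ with $r_n\to\infty$. These data define a gauge, and $(x_n)\in\cC_V(b_0)$. Applying Lemma \ref{step}(ii) $d$ times gives $(y_n)\in\cC_V(b_0)$ with $(x_n-dy_n)\in\cC_V(b_d)$. For large $n$ this contradicts the choice of $x_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
Let $(x_n)\in\cC_V(b)$ be a sequence of negligible cocycles, each of which is a coboundary in $\cC_V$. We claim that $(x_n)$ is a coboundary in $\cC_V(b)$. This is clear for $b=\infty$. Otherwise $x_n\preceq(c_n+e_n,Ar_n)$, with $A$ constant and $e_n=o(r_n)$. For each $\varepsilon>0$, Lemmas \ref{shrink} and \ref{bounded}(ii) give a constant $B_\varepsilon$ and cochains $y_n$ such that
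$$x_n=dy_n,\qquad y_n\preceq(c_n+e_n+\varepsilon Ar_n+B_\varepsilon,\ 2Ar_n+B_\varepsilon).$$
Letting $\varepsilon=\varepsilon_n$ tend to zero so slowly that $B_{\varepsilon_n}=o(r_n)$ proves the claim.

Since $\cC_V$ has no cohomology in negative degrees, it follows that the same holds for $\cC_V(b)$. Take $V=k[K/H]$, and pass to the colimit over the open subgroups $H$ of $K$. This gives $E^i(\cF(b))=0$ for $i<0$.

By (I), we now have $H^0(\cC_V(b))=\Hom_K(V,E^0(\cF(b)))$. In degree zero, the claim says that
$$\Hom_K(\sigma,E^0(\cF(b)))\to\Hom_K(\sigma,E^0(\cF(\infty)))$$
is injective for every weight $\sigma$. The kernel of $E^0(\cF(b))\to E^0(\cF(\infty))$ therefore contains no weight, and must be zero.
\end{proof}

\section{Finiteness Theorems}

\subsection{Cuspidal Parts}
\begin{defn}
The \emph{cuspidal part} of $\Hom_K(\sigma,\pi)$ is $C(\sigma,\pi):=\bigcap_{\alpha\in\Delta}\ker(s_\alpha)$.
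\end{defn}

\begin{prop}\label{cusp}
If $Y$ is positive, then $C(\sigma,\pi_Y)$ is a finitely generated $k[\Lambda_G]$-module.
\end{prop}

\begin{proof}
By Lemma \ref{shrink}, its elements are represented by cocycles of uniformly bounded radius. Now apply Lemma \ref{bounded}(i).
\end{proof}

Consider a chain $\bM=(G=M_0\supset M_1\supset\dots\supset M_j)$ of standard Levi subgroups, each one maximal in the preceding one. Iterating the constructions of Section \ref{const} along the chain, we obtain a weight $\sigma_\bM$ and a representation $\pi_\bM$ of $M_j$, together with a map
$$s_\bM:\Hom_K(\sigma,\pi)\to\Hom_{K\cap M_j}(\sigma_\bM,\pi_\bM).$$
Let $\mathrm{Fil}_j$ be the intersection of the kernels of the $s_\bM$ for the chains of length $j$. This is an increasing filtration, with $\mathrm{Fil}_0=0$ and $\mathrm{Fil}_{d+1}=\Hom_K(\sigma,\pi)$. By construction we have injections
\begin{equation}\label{fil}
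\mathrm{Fil}_{j+1}/\mathrm{Fil}_j\hookrightarrow\bigoplus_{\bM\text{ of length }j}C(\sigma_\bM,\pi_\bM),
\end{equation}
which are functorial in $\pi$. If $\pi$ is of finite type, then Propositions \ref{dual}, \ref{levi} and \ref{cusp} show that $C(\sigma_\bM,\pi_\bM)$ is finitely generated over $k[\Lambda_\bM]$, where $\Lambda_\bM:=\Lambda_{M_j}$.

\subsection{Endomorphism Algebras}
\begin{thm}\label{main}
Let $\pi$ be a representation of finite type. Then each $C(\sigma_\bM,\pi_\bM)$ is a finitely generated $k[\Lambda_\bM]$-module, and the homomorphism
$$\End_G(\pi)\to\prod_{\sigma,\bM}\End_{k[\Lambda_\bM]}\big(C(\sigma_\bM,\pi_\bM)\big)$$
has nilpotent kernel. In particular, $\End_G(\pi)$ satisfies a polynomial identity.
\end{thm}

\begin{proof}
The first claim was just proved. Let $\mathfrak{n}$ be the kernel. By \eqref{fil}, the ideal $\mathfrak{n}^{d+1}$ kills the $K$-socle of $\pi$. It therefore lowers the $K$-socle filtration by at least one step. Now $\pi$ is generated by a finite-dimensional $K$-subrepresentation, say of Loewy length $l$. Hence $\mathfrak{n}^{(d+1)l}=0$.

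The product is finite, and each factor is a finite module over a commutative ring. So $\End_G(\pi)/\mathfrak{n}$ satisfies a polynomial identity, and $\End_G(\pi)$ satisfies a power of it.
\end{proof}

\begin{cor}
Let $\pi$ be of finite type.
\begin{enumerate}[(i)]
\item The primitive quotients of $\End_G(\pi)$ are simple algebras of bounded dimension over their centers.
\item The representation $\pi$ is a finite direct sum of indecomposable representations.
\item If $\pi$ is irreducible, then $\End_G(\pi)=k$, and so $\pi$ has a central character.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is Kaplansky's theorem. A nonzero idempotent acts nontrivially on one of the modules $C(\sigma_\bM,\pi_\bM)$, and these have finite uniform dimension. This bounds the size of a family of nonzero orthogonal idempotents, which gives (ii).

In case (iii), $\End_G(\pi)$ is a division algebra. Choose a nonzero module $C=C(\sigma_\bM,\pi_\bM)$, and a maximal ideal $\mathfrak{m}$ of $k[\Lambda_\bM]$ in its support. The division algebra acts faithfully on the finite-dimensional space $C/\mathfrak{m}C$, so it equals $k$.
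\end{proof}

\subsection{Admissible and Supersingular Subrepresentations}
\begin{thm}\label{adm}
If $\pi$ is of finite type, then the sum of its admissible subrepresentations is admissible.
\end{thm}

\begin{proof}
Let $\pi'\subset\pi$ be admissible. Then $\pi'_\bM$ is an admissible subrepresentation of $\pi_\bM$, so $C(\sigma_\bM,\pi'_\bM)$ is a finite-dimensional submodule of $C(\sigma_\bM,\pi_\bM)$. A noetherian module has a largest finite-dimensional submodule. By \eqref{fil}, the dimension of $\Hom_K(\sigma,\pi')$ is therefore bounded independently of $\pi'$.

Since $F$ has characteristic zero, finite sums of admissible subrepresentations are admissible. The sum of all of them thus has finite-dimensional $K$-socle. It embeds in the injective envelope of this socle over $K$, so it is admissible.
\end{proof}

\begin{thm}\label{hom}
Let $\pi$ be of finite type. Let $\tau$ be a finitely generated representation such that $\tau_N=0$ for every maximal standard parabolic subgroup $MN$. Then $\Hom_G(\tau,\pi)$ is a finitely generated $k[\Lambda_G]$-module.
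\end{thm}

\begin{proof}
Write $\pi=\pi_Y$, and choose a finite-dimensional $K$-subrepresentation $V$ which generates $\tau$. Then $\Hom_G(\tau,\pi)\subset H^0(\cC_V)$. By Lemma \ref{bounded}(i), it suffices to represent these classes by cocycles of uniformly bounded radius. Suppose this is impossible. Then there are $f_n\in\Hom_G(\tau,\pi)$ for which the least radius $r_n$ of a representative tends to infinity. Define $b_0,\dots,b_d$ as in \eqref{chain}, starting from $\cL=\emptyset$.

The representation $E^0(\cF(\infty))$ is the space of smooth vectors in $\prod_n\pi/\bigoplus_n\pi$. The sequence $(f_n)$ defines a $G$-equivariant map $f$ from $\tau$ to this space. By Theorem \ref{control}, each $E^0(\cF(b_j))$ is a subrepresentation of it. We have $f(V)\subset E^0(\cF(b_0))$, and therefore $f(\tau)\subset E^0(\cF(b_0))$.

By Lemma \ref{step}(i), each quotient $E^0(\cF(b_{j-1}))/E^0(\cF(b_j))$ embeds in a representation $\Ind_P^GW$, and $\Hom_G(\tau,\Ind_P^GW)=0$. Hence $f(\tau)\subset E^0(\cF(b_d))$, so the class of $(f_n)$ comes from $H^0(\cC_V(b_d))$. For large $n$, $f_n$ then has a representative of radius at most $\theta r_n$, which is a contradiction.
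\end{proof}

Let $\mathcal{H}=\End_G(\cind_{I(1)}^G1)$ be the pro-$p$-Iwahori-Hecke algebra.

\begin{cor}\label{ssing}
If $\pi$ is of finite type and $\mathcal{M}$ is a simple supersingular right $\mathcal{H}$-module, then $\Hom_{\mathcal{H}}(\mathcal{M},\pi^{I(1)})$ is finite-dimensional.
\end{cor}

\begin{proof}
This space is $\Hom_G(\tau,\pi)$, where $\tau=\mathcal{M}\otimes_{\mathcal{H}}\cind_{I(1)}^G1$. The representation $\tau$ is finitely generated and has a central character. Ollivier and Vign\'eras \cite{OV18} show that this tensor product commutes with the left adjoints of parabolic induction, and that the left adjoint for a proper parabolic subgroup kills $\mathcal{M}$. Thus $\tau_N=0$, and Theorem \ref{hom} applies.
\end{proof}

\section{Some Remarks}\label{remarks}

\subsection{The Case of $\mathrm{U}(2,1)$}
Let $G=\mathrm{U}(2,1)(E/F)$. By Lemma \ref{tree}, all of the above holds for every finitely presented representation, whatever the residue field. Here $\Lambda_G$ is trivial and $\Lambda_T\cong\mathbb{Z}$. Modulo a nilpotent ideal, $\End_G(\pi)$ therefore embeds in the product of a finite-dimensional algebra with an algebra finite over $k[z^{\pm1}]$.

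For $E/F$ unramified and $p$ odd, Kozio\l{} and Xu \cite{KX15} attach to each simple supersingular module $\mathcal{M}$ a coefficient system $\mathcal{D}_{\mathcal{M}}$ on the tree $X$. The representation $H_0(X,\mathcal{D}_{\mathcal{M}})$ is finitely presented. It is generated by a copy of $\mathcal{M}$, so its Jacquet module vanishes. By Theorem \ref{hom}, the space of maps from it to any finitely presented representation is finite-dimensional. In particular, its endomorphism algebra is finite-dimensional.

\subsection{Limits of the Method}
Theorem \ref{main} is weaker than Bernstein's theorem in form. We embed $\End_G(\pi)/\mathfrak{n}$ in an algebra which is finite over its center, but we do not claim that $\End_G(\pi)$ is noetherian. Nor do we prove that $\pi^{I(1)}$ is finitely generated over $\mathcal{H}$.

In higher rank we use the full strength of the finite type hypothesis, so the prediction of \cite{EGH} is not established here for representations which are merely finitely presented. Finally, Lemma \ref{step} relies on working in the lowest cohomological degree. Our argument therefore does not treat endomorphism algebras of arbitrary complexes of finite type.

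\end{document}
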